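\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\O{{\mathcal O}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}

\title{\bf\Large Birational localization of holomorphic vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

In \cite{Bo}, R. Bott computed the Chern numbers of a compact complex manifold from the zeros of a holomorphic vector field. J. Carrell and D. Lieberman \cite{CL} then found that the zeros control much more. If $X$ is compact K\"ahler and the zero set $Z$ is not empty, then $H^q(X,\Omega^p)=0$ whenever $|p-q|>\dim Z$. In this paper we show that, on a projective manifold, the zeros determine the birational type itself.

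We follow the pattern that M. Abate, F. Bracci, T. Suwa and F. Tovena \cite{ABST} work out for Atiyah classes: an invariant is shown to vanish where a geometric object is regular, and it then reduces to a residue on the singular set. Our invariant lies in the free abelian group $\Bir_n$ on the birational classes of $n$-dimensional varieties. Every variety $Z$ of dimension at most $n$, however singular, has a class $\beta_n(Z)\in\Bir_n$. Call a connected component of the zero set of a vector field a \emph{source} if the non-zero eigenvalues of the linear part along it, if any, lie in an open half-plane bounded by a line through $0$. The main result (Theorem~\ref{main}) is the following.

\begin{quote}\it
A holomorphic vector field with a zero on a projective manifold $X$ of dimension $n$ has a source. For every source $Z$, the birational class of $X$ equals $\beta_n(Z)$. In particular $X$ is birational to $Y\times\P^{n-\dim Z}$ for a projective manifold $Y$, and one may take $Y=Z$ if $Z$ is smooth as a reduced variety.
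\end{quote}

\noindent No non-degeneracy is assumed, and the linear part may be zero. The case $\dim Z=0$ gives Carrell's conjecture: a projective manifold carrying a holomorphic vector field with a finite non-empty zero set is rational. Zero sets of positive dimension give further rationality theorems. For instance, a rationally connected manifold is rational as soon as it carries a vector field with a source of dimension at most two, and every Fano fourfold of Picard number one with infinite automorphism group is rational.

H. Matsumura \cite{Ma} proved that a non-zero vector field with a zero forces $X$ to be ruled, which splits off one factor $\P^1$. For semisimple vector fields the theorem follows from the decomposition of A. Bia\l ynicki-Birula \cite{BB}. The difficulty lies in the nilpotent part, where the linear part provides no attracting cell. Carrell's conjecture was known for surfaces \cite{CHK} and under a genericity hypothesis on the linear part \cite{Li}, and further special cases are due to J. Konarski and J.-M. Hwang. A proof for isolated zeros, by means of finite volume flows, is announced in a preprint of W. Hu \cite{Hu2}. We know of no published version and have not checked that argument, and nothing below depends on it. To our knowledge the theorem for zero sets of arbitrary dimension is new, as is its version for unipotent groups over any field of characteristic zero (Theorem~\ref{unipotent}).

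The tools come from the theory of motivic measures. M. Larsen and V. Lunts \cite{LL} showed that stable birational types can be computed by cutting and pasting, and F. Bittner \cite{Bi} gave the presentation of the Grothendieck group of varieties that underlies this. Versions that keep track of the dimension are due to M. Kontsevich and Yu. Tschinkel \cite{KT} and to J. Nicaise and J. Ottem \cite{NO}. The construction of $\beta_n$ belongs to these works, and we claim no novelty for it. It is also classical that an action of the additive group cuts the complement of its fixed locus into cylinders. This has been used to compute Euler characteristics and other additive invariants \cite{BB2,Hu1}, and together with \cite{LL} it gives stable rationality when the fixed locus is a point. Stable rationality is strictly weaker than rationality \cite{BCSS}. Our point is that the cylinders can be removed without ever leaving dimension $n$, so that no stabilization is needed.

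In Section~1 we construct $\beta_n$, with full proofs since the control of dimensions is essential. Section~2 contains the vanishing theorem, and Section~3 the resulting localization for unipotent groups. In Section~4 we use the first Atiyah class to make a vector field linear in a projective embedding. The main theorem is proved in Section~5 and applied to rationality questions in Section~6. In Section~7 we compute a residue and show that the hypotheses are needed.

\section{Birational classes}

In Sections 1--3 we work over a field $k$ of characteristic zero. A \emph{variety} is a reduced quasi-projective $k$-scheme, possibly reducible or of mixed dimension. Locally closed subsets carry their reduced structure. We fix an integer $n\ge0$.

\subsection{Smooth varieties}

\begin{definition}
Let $\Bir_n$ be the free abelian group on the $k$-birational classes of irreducible varieties of dimension $n$. Let $Y$ be a smooth projective variety whose connected components $Y_1,\dots,Y_s$ have dimensions $d_1,\dots,d_s\le n$. We denote by $\{Y\}\in\Bir_n$ the sum of the classes of the varieties $Y_i\times\P^{n-d_i}$. In particular $\{\emptyset\}=0$.
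\end{definition}

A vector bundle is trivial on a dense Zariski open set. Hence $\{P\}=\{Y\}$ if $P$ is the projectivization of a vector bundle of positive rank on $Y$ and $\dim P\le n$.

\begin{lemma}\label{blowup}
Let $Y$ be smooth and projective of dimension at most $n$, and let $C\subset Y$ be smooth and closed. Let $Y'$ be the blow-up of $Y$ along $C$ and $E$ the exceptional divisor. Then
\[
\{Y'\}-\{E\}=\{Y\}-\{C\}.
\]
\end{lemma}

\begin{proof}
We may assume that $Y$ is connected. If $C=Y$, then $Y'$ is empty and both sides vanish. Otherwise $Y'$ is birational to $Y$, and $E$ is the projectivized normal bundle of $C$.
\end{proof}

By a \emph{pair} $(Y,D)$ we mean a smooth projective variety $Y$ of dimension at most $n$ with smooth divisors $D_1,\dots,D_r$, possibly disconnected or empty, whose sum $D$ has simple normal crossings. We call it a \emph{compactification} of $Y\setminus D$. For $I\subset\{1,\dots,r\}$ put $D_I=\bigcap_{i\in I}D_i$, with $D_\emptyset=Y$, and set
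\[
\beta(Y,D)=\sum_I(-1)^{|I|}\{D_I\}.
\]
This sum does not change if a divisor $D_i$ is replaced by the list of its connected components.

A smooth closed subvariety $C\subset Y$ has \emph{normal crossings} with $D$ if near each point there are local parameters in which $C$ and each $D_i$ through the point are defined by the vanishing of some of the parameters. In this case let $Y'$ be the blow-up along $C$, let $E$ be the exceptional divisor, and let $D'_i$ be the strict transform of $D_i$. With $D'=D'_1+\dots+D'_r+E$, we obtain a pair $(Y',D')$, the \emph{blow-up of $(Y,D)$ along $C$}.

We use the following two results.

\smallskip
\noindent(R) \emph{Resolution} \cite{Hi}. Every smooth variety $U$ of dimension at most $n$ has a compactification $(Y,D)$. Given a smooth closed $W\subset U$, we may choose it so that the closure of $W$ is smooth and has normal crossings with $D$.

\smallskip
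\noindent(F) \emph{Weak factorization} \cite[Theorem 0.3.1 and the remarks following it]{AKMW}, see also \cite[Section 2]{Bi}. Any two compactifications of $U$ are joined by a finite chain of compactifications of $U$. Of two consecutive members, one is the blow-up of the other along a smooth irreducible center that lies in the boundary and has normal crossings with it.

\begin{lemma}\label{pairs}
If $(Y',D')$ is the blow-up of $(Y,D)$ along $C$, then
\[
\beta(Y',D')=\beta(Y,D)-\sum_I(-1)^{|I|}\{C\cap D_I\}.
\]
\end{lemma}

\begin{proof}
In the standard charts of the blow-up one sees that $D'_I=\bigcap_{i\in I}D'_i$ is the blow-up of $D_I$ along the smooth subvariety $C\cap D_I$, with exceptional divisor $E\cap D'_I$. Therefore, by Lemma~\ref{blowup},
\[
\beta(Y',D')=\sum_I(-1)^{|I|}\bigl(\{D'_I\}-\{E\cap D'_I\}\bigr)
=\sum_I(-1)^{|I|}\bigl(\{D_I\}-\{C\cap D_I\}\bigr).\qedhere
\]
\end{proof}

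\begin{proposition}\label{smooth}
Let $U$ be a smooth variety of dimension at most $n$.
\begin{enumerate}
\item[\rm(1)] The element $\beta(U):=\beta(Y,D)$ is the same for all compactifications $(Y,D)$ of $U$.
\item[\rm(2)] If $W\subset U$ is smooth and closed, then $\beta(U)=\beta(W)+\beta(U\setminus W)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By (F) it suffices to consider one blow-up with irreducible center $C\subset D$. We may assume that $C\subset D_1$. Then $C\cap D_I=C\cap D_{I\cup\{1\}}$ for every $I$ not containing $1$. Thus the terms of the sum in Lemma~\ref{pairs} cancel in pairs.

(2) Choose $(Y,D)$ as in (R), and let $C$ be the closure of $W$. No component of $C$ lies in $D$, so the divisors $C\cap D_i$ make $C$ a compactification of $W$. Hence the sum in Lemma~\ref{pairs} is $\beta(W)$. On the other hand, the blow-up $(Y',D')$ along $C$ is a compactification of $U\setminus W$.
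\end{proof}

\subsection{Arbitrary varieties}

\begin{theorem}\label{beta}
To every variety $Z$ of dimension at most $n$ one can attach an element $\beta(Z)=\beta_n(Z)\in\Bir_n$, depending only on its isomorphism class and agreeing with the one above if $Z$ is smooth, with the following properties.
\begin{enumerate}
\item[\rm(1)] If $Z$ is smooth and projective, then $\beta(Z)=\{Z\}$.
\item[\rm(2)] If $W\subset Z$ is closed, then $\beta(Z)=\beta(W)+\beta(Z\setminus W)$.
\item[\rm(3)] Let $d=\dim Z$, and let $\tilde Z_1,\dots,\tilde Z_s$ be smooth projective models of the $d$-dimensional irreducible components of $Z$. Then $\beta(Z)-\sum_i\{\tilde Z_i\}$ is an integral combination of classes $\{Y\}$ with $Y$ smooth, projective, irreducible and of dimension less than $d$.
\end{enumerate}
\end{theorem}

\begin{proof}
By a stratification of $Z$ we mean a chain of closed subsets $\emptyset=T_0\subset T_1\subset\dots\subset T_m=Z$ whose strata $T_j\setminus T_{j-1}$ are smooth. Stratifications exist by generic smoothness and noetherian induction. We set
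\[
\beta(Z)=\sum_j\beta(T_j\setminus T_{j-1}).
\]
If $Z$ is smooth, this is the element already defined, by Proposition~\ref{smooth}(2) and induction on $m$.

Let $(T'_l)$ be a second stratification of an arbitrary $Z$. Choose a stratification of each set $P_{jl}=(T_j\setminus T_{j-1})\cap(T'_l\setminus T'_{l-1})$, and let $b_{jl}$ be the corresponding sum. For fixed $j$ these stratifications concatenate to a stratification of the smooth variety $T_j\setminus T_{j-1}$. Hence $\beta(T_j\setminus T_{j-1})=\sum_lb_{jl}$. Likewise $\beta(T'_l\setminus T'_{l-1})=\sum_jb_{jl}$. Thus $\beta(Z)$ is well defined.

For (1) take $D=\emptyset$. For (2) concatenate stratifications of $W$ and of $Z\setminus W$. For (3), choose a stratification whose last stratum $U$ is open and dense in the union of the $d$-dimensional components, all other strata having smaller dimension. If $(Y,D)$ compactifies $U$, then $\{Y\}=\sum_i\{\tilde Z_i\}$. Every other term in the definition of $\beta(Z)$ comes from a smooth projective variety of dimension less than $d$.
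\end{proof}

\section{A vanishing theorem}

\begin{lemma}\label{cylinder}
If $S$ is a variety of dimension at most $n-1$, then $\beta(S\times\A^1)=0$.
\end{lemma}

\begin{proof}
By Theorem~\ref{beta}(2) we may assume that $S$ is smooth. Let $(Y,D)$ be a compactification of $S$. Then $Y\times\P^1$, with the divisors $D_i\times\P^1$ and $Y\times\{\infty\}$, is a compactification of $S\times\A^1$ of dimension at most $n$. Hence
\[
\beta(S\times\A^1)=\sum_I(-1)^{|I|}\bigl(\{D_I\times\P^1\}-\{D_I\}\bigr)=0.\qedhere
\]
\end{proof}

For a finite dimensional vector space $V$, we write $\P(V)$ for the space of lines in $V$. The following theorem plays the part that the Bott type vanishing theorem plays in \cite{ABST}.

\begin{theorem}\label{vanishing}
Let $N$ be a nilpotent endomorphism of $V$. Let $W\subset\P(V)$ be a closed subvariety of dimension at most $n$, invariant under the action $t\mapsto e^{tN}$ of the additive group, and put $W_0=W\cap\P(\ker N)$. Then
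\[
\beta(W\setminus W_0)=0,\qquad\text{and hence}\qquad\beta(W)=\beta(W_0).
\]
\end{theorem}

\begin{proof}
Let $\ell_1,\dots,\ell_m$ be a basis of $V^*$. For $j\ge1$ and $1\le i\le m+1$ consider the closed sets
\[
F_{j,i}=\{\,[x]\in W\mid N^{j+1}x=0,\ \ell_1(N^jx)=\dots=\ell_{i-1}(N^jx)=0\,\}.
\]
They decrease with $i$, from $F_{j,1}=W\cap\P(\ker N^{j+1})$ to $F_{j,m+1}=W\cap\P(\ker N^j)$. Together they form a finite chain joining $W$ to $W_0$. By Theorem~\ref{beta}(2) it suffices to show that $\beta$ vanishes on each difference
\[
G=F_{j,i}\setminus F_{j,i+1}=\{\,[x]\in F_{j,i}\mid\ell_i(N^jx)\ne0\,\}.
\]

If $N^{j+1}x=0$, then
\[
N^je^{tN}x=N^jx,\qquad N^{j-1}e^{tN}x=N^{j-1}x+tN^jx.
\]
So $G$ is invariant, and the regular function
\[
\sigma([x])=\frac{\ell_i(N^{j-1}x)}{\ell_i(N^jx)}
\]
on $G$ satisfies $\sigma(e^{tN}y)=\sigma(y)+t$. Let $S=\sigma^{-1}(0)$. The morphism $S\times\A^1\to G$ given by $(y,t)\mapsto e^{tN}y$ is an isomorphism, with inverse $y\mapsto(e^{-\sigma(y)N}y,\sigma(y))$. In particular $\dim S\le n-1$, and Lemma~\ref{cylinder} gives $\beta(G)=0$.
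\end{proof}

\section{Localization by unipotent groups}

We first record what an equality in $\Bir_n$ means geometrically.

\begin{proposition}\label{meaning}
Let $X$ be an irreducible smooth projective variety of dimension $n$. Let $Z$ be a projective variety of dimension $d\le n$ such that $\{X\}=\beta(Z)$. Then $Z$ is not empty, and\,:
\begin{enumerate}
\item[\rm(1)] $X$ is birational to $Y\times\P^{n-d}$ for an irreducible smooth projective variety $Y$ of dimension $d$;
\item[\rm(2)] if $Z$ is smooth, then it is connected and one may take $Y=Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
The class $\{X\}$ is an element of the basis of the free abelian group $\Bir_n$. In particular it is not zero, so $Z\ne\emptyset$. By Theorem~\ref{beta}(3), it is an integral combination of basis elements $\{Y'\}$ with $\dim Y'\le d$. It must therefore be one of them, which means that $X$ is birational to $Y'\times\P^{n-\dim Y'}$. Take $Y=Y'\times\P^{d-\dim Y'}$.

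If $Z$ is smooth, then $\beta(Z)=\{Z\}$ is a sum of basis elements, one for each connected component. This gives (2).
\end{proof}

\begin{theorem}\label{unipotent}
Let $X$ be a geometrically irreducible smooth projective variety of dimension $n$ over $k$. Let a connected unipotent $k$-group $U$ act on $X$, and let $Z$ be its fixed locus. Then
\[
\{X\}=\beta(Z).
\]
In particular, the conclusions of Proposition~\ref{meaning} hold over $k$. If $Z$ is finite, then $X$ is $k$-rational.
\end{theorem}

\begin{proof}
Since $X$ is normal and $U$ is connected, some power of an ample line bundle on $X$ is $U$-linearizable \cite[Corollary 1.6]{MFK}. So $X$ embeds equivariantly in $\P(V)$ for a representation $V$ of $U$. The Lie algebra $\mathfrak u$ of $U$ acts on $V$ by nilpotent endomorphisms.

Choose ideals $0=\mathfrak u_0\subset\mathfrak u_1\subset\dots\subset\mathfrak u_r=\mathfrak u$ with $\dim\mathfrak u_i=i$. Let $V_i$ be the common kernel of $\mathfrak u_i$, which is $U$-stable, and put $X_i=X\cap\P(V_i)$. Then $X_0=X$ and $X_r=Z$. An element of $\mathfrak u_i\setminus\mathfrak u_{i-1}$ acts on $V_{i-1}$ with kernel $V_i$, and its flow preserves $X_{i-1}$. Theorem~\ref{vanishing} gives $\beta(X_{i-1})=\beta(X_i)$. Hence $\{X\}=\beta(X)=\beta(Z)$.

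If $Z$ is finite, then $X$ is birational to $\P^n$ over a finite extension $k'$ of $k$, viewed as a $k$-variety. Since $X$ is geometrically irreducible, $k'=k$.
\end{proof}

\section{Vector fields and the Atiyah class}

From now on $k=\C$, and manifolds are connected. Let $X$ be a projective manifold of dimension $n$, and let $v$ be a holomorphic vector field on $X$ with at least one zero. The results of this section are classical (cf.\ \cite{CL,Li}). We give the proofs in the form we need.

\subsection{Lifting to an ample line bundle}

Let $L$ be a very ample line bundle, and let $\nabla$ be the $(1,0)$-connection of a Hermitian metric on $L$ with positive curvature. If $\theta$ is the connection form in a local holomorphic frame, the first Atiyah form \cite[Section 1]{ABST} is
\[
\omega=a^1(\nabla)=\frac{\sqrt{-1}}{2\pi}\,\bar\partial\theta.
\]
It is a K\"ahler form. Its contraction with $v$ is the $\bar\partial$-closed $(0,1)$-form
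\begin{equation}\label{eta}
\eta=\iota_v\omega=-\frac{\sqrt{-1}}{2\pi}\,\bar\partial\bigl(\theta(v)\bigr).
\end{equation}

\begin{lemma}\label{exact}
The form $\eta$ is $\bar\partial$-exact.
\end{lemma}

\begin{proof}
By Hodge theory $\eta=\bar\alpha+\bar\partial g$, with $\alpha$ a closed holomorphic $1$-form. The holomorphic function $\alpha(v)$ is constant, and it is zero because $v$ has a zero. Contracting the identity $\alpha\wedge\omega^n=0$ with $v$, we get $\alpha\wedge\eta\wedge\omega^{n-1}=0$. By the Stokes formula, $\int_X\alpha\wedge\bar\alpha\wedge\omega^{n-1}=0$. Hence $\alpha=0$.
\end{proof}

\begin{proposition}\label{linear}
There are an embedding $X\subset\P(V)$ and an endomorphism $A$ of $V$ such that the flow of $v$ is the restriction of $e^{tA}$.
\end{proposition}

\begin{proof}
Write $\eta=\frac{\sqrt{-1}}{2\pi}\bar\partial f$. By \eqref{eta}, the function $\theta(v)+f$ is holomorphic in each local frame. Therefore the operator $\delta s=\nabla_vs+fs$ preserves holomorphic sections of $L$. It satisfies $\delta(gs)=v(g)s+g\,\delta s$.

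Let $V=H^0(X,L)^*$, and let $A$ be the transpose of $\delta$. In a local holomorphic frame $e$, the embedding defined by $L$ lifts to the $V$-valued map $\phi$ given by $\phi(x)(s)=(s/e)(x)$. The Leibniz rule gives $v(\phi)=A\phi-(\delta e/e)\phi$. Thus the embedding sends $v$ to the vector field induced by $A$ on $\P(V)$.
\end{proof}

\subsection{The Jordan decomposition}\label{jordan}

Write $A=A_s+N$, with $A_s$ semisimple, $N$ nilpotent and $A_sN=NA_s$. Let $a_1,\dots,a_r$ be the distinct eigenvalues of $A_s$, and let $V_1,\dots,V_r$ be the eigenspaces. The zeros of $v$ are the eigenlines of $A$ that lie in $X$, so that
\begin{equation}\label{zeros}
\{v=0\}=\bigsqcup_i X\cap\P(V_i\cap\ker N).
\end{equation}

Let $\Lambda\subset\C$ be the additive group generated by $a_1,\dots,a_r$. Call $c\in\C^*$ \emph{generic} if $\re(c(a_j-a_i))\ne0$ for all $i\ne j$. Given a generic $c$, choose $h\in\Hom(\Lambda,\Z)$ such that
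\begin{equation}\label{signs}
h(a_j-a_i)\ \text{ has the sign of }\ \re\bigl(c(a_j-a_i)\bigr)\qquad\text{for all } i\ne j.
\end{equation}
This is possible because these conditions define a non-empty open cone in $\Hom(\Lambda,\R)$. Let $\tau\in\C^*$ act on $V_i$ as multiplication by $\tau^{h(a_i)}$.

\begin{lemma}\label{torus}
This action of $\C^*$ and the flow $e^{tN}$ commute and preserve $X$. The fixed locus of $\C^*$ in $X$ is $\bigsqcup_iX\cap\P(V_i)$. If $p$ is a zero of $v$, the weights of $\C^*$ on $T_pX$ are the integers $h(\lambda)$, where $\lambda$ runs over the eigenvalues of the linear part of $v$ at $p$. Each such $\lambda$ is of the form $a_j-a_i$.
\end{lemma}

\begin{proof}
The two actions commute because $N$ preserves each $V_i$. Let $I_m\subset\Sym^mV^*$ be the part of degree $m$ of the ideal of $X$. It is stable under the derivation induced by $A$. It is therefore stable under the semisimple and nilpotent parts of this derivation, which are induced by $A_s$ and $N$. In particular $e^{tN}$ preserves $X$. Moreover $I_m$ is spanned by eigenvectors of $A_s$. Since $h$ is additive, $\C^*$ acts by a scalar on each eigenspace of $A_s$ in $\Sym^mV^*$. So $\C^*$ preserves $X$ as well. The integers $h(a_i)$ are distinct by \eqref{signs}, which gives the fixed locus.

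Let $p=[x]$ with $x\in V_i\cap\ker N$. The space $T_p\P(V)=\Hom(\C x,V/\C x)$ is the direct sum of the subspaces coming from $V_1,\dots,V_r$. The linear part of the vector field is induced by $A-a_i$. On the $j$-th summand it has the single eigenvalue $a_j-a_i$, while $\C^*$ has weight $h(a_j-a_i)$. The subspace $T_pX$ is stable under the linear part, so it is the direct sum of its intersections with these summands.
\end{proof}

\section{Residues of holomorphic vector fields}

The coefficients of the characteristic polynomial of the linear part of $v$ are holomorphic functions on the zero set. They are therefore constant on each of its connected components.

\begin{definition}
A connected component $Z$ of the zero set of $v$ is a \emph{source} if there is $c\in\C^*$ such that $\re(c\lambda)>0$ for every non-zero eigenvalue $\lambda$ of the linear part of $v$ along $Z$. We call $\beta_n(Z)\in\Bir_n$ the \emph{birational residue} of $v$ at $Z$.
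\end{definition}

\begin{remark}
A component along which the linear part is nilpotent is a source. The residue depends only on $n$ and on the reduced variety $Z$. Neither the scheme structure of the zero set nor its embedding in $X$ plays any part.
\end{remark}

We use two more classical theorems.

\smallskip
\noindent(BB) \cite{BB}. Let $\C^*$ act on a projective manifold $X$, and let $F$ be a connected component of the fixed locus. Then $F$ is smooth, and $T_pF$ is the part of weight zero of $T_pX$ for $p\in F$. The set $F^+=\{x\mid\lim_{\tau\to0}\tau x\in F\}$ is locally closed. It is a Zariski locally trivial bundle over $F$, whose fibers are affine spaces of dimension equal to the number of positive weights on $T_pX$.

\smallskip
\noindent(H) \cite{Ho}. The fixed locus of an action of the additive group on a connected projective variety is connected.

\smallskip
By (BB), $F^+$ is dense in $X$ if and only if no weight along $F$ is negative. Since the sets $F^+$ partition $X$, there is such a component $F$.

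\begin{theorem}\label{main}
Let $X$ be a projective manifold of dimension $n$, and let $v$ be a holomorphic vector field on $X$ with at least one zero. Then $v$ has a source. If $Z$ is any source and $d=\dim Z$, then\,:
\begin{enumerate}
\item[\rm(1)] $\{X\}=\beta_n(Z)$ in $\Bir_n$;
\item[\rm(2)] $X$ is birational to $Y\times\P^{n-d}$ for a projective manifold $Y$ of dimension $d$;
\item[\rm(3)] if the reduced variety $Z$ is smooth, then $X$ is birational to $Z\times\P^{n-d}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take a generic $c$ and the action of $\C^*$ constructed in Subsection~\ref{jordan}. Let $F$ be a connected component of its fixed locus. The flow $e^{tN}$ commutes with $\C^*$, so it preserves $F$. By \eqref{zeros}, the set $F_0=F\cap\P(\ker N)$ is the set of zeros of $v$ in $F$. Theorem~\ref{vanishing} gives
\begin{equation}\label{Ffixed}
\{F\}=\beta(F)=\beta(F_0).
\end{equation}
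In particular $F_0$ is not empty, and by (H) it is connected. All the zeros of $v$ are fixed by $\C^*$. Hence $F\mapsto F_0$ is a bijection from the connected components of the fixed locus onto those of the zero set.

By Lemma~\ref{torus} and \eqref{signs}, the following two conditions are equivalent\,:
\begin{enumerate}
\item[(a)] no weight of $\C^*$ along $F$ is negative;
\item[(b)] $\re(c\lambda)>0$ for every non-zero eigenvalue $\lambda$ of the linear part of $v$ along $F_0$.
\end{enumerate}
Since (a) holds for some $F$, a source exists.

Now let $Z$ be any source. The condition on $c$ in the definition of a source is open, so it is satisfied by a generic $c$. Use this $c$ above, and let $F$ be the component with $F_0=Z$. Then (b) holds, and so does (a). By (BB), $X$ is birational to $F\times\P^{n-\dim F}$, that is, $\{X\}=\{F\}$. Together with \eqref{Ffixed} this proves (1). Statements (2) and (3) follow from Proposition~\ref{meaning}.
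\end{proof}

\begin{remark}
The proof compares coefficients in a free abelian group. It does not exhibit the birational map, and we do not claim that $X$ has a decomposition into affine cells when the zeros are isolated.
\end{remark}

\section{Rationality}

We begin with isolated zeros. The first statement below contains Carrell's conjecture.

\begin{corollary}\label{carrell}
Let $X$ be a compact K\"ahler manifold of dimension $n$, and let $v$ be a holomorphic vector field on $X$ with non-empty zero set.
\begin{enumerate}
\item[\rm(1)] If the zero set is finite, then $X$ is projective and rational.
\item[\rm(2)] If the zero set has dimension one, then $X$ is projective and birational to $C\times\P^{n-1}$ for a compact Riemann surface $C$.
\end{enumerate}
\end{corollary}

\begin{proof}
The vanishing theorem of \cite{CL} quoted in the introduction gives $H^0(X,\Omega^2)=0$ in both cases. So $X$ is projective by Kodaira's embedding theorem. Now apply Theorem~\ref{main}(2) to a source.
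\end{proof}

On a projective manifold a single zero can suffice. The next statement is the case of Theorem~\ref{main} in which the source is a point.

\begin{corollary}\label{onezero}
Suppose that a holomorphic vector field on a projective manifold $X$ has an isolated zero at which the non-zero eigenvalues of the linear part, if any, lie in an open half-plane bounded by a line through $0$. Then $X$ is rational, whatever the other zeros are.
\end{corollary}

We turn to zero sets of positive dimension.

\begin{corollary}\label{rc}
Let $X$ be a rationally connected projective manifold. If $X$ carries a holomorphic vector field with a source of dimension at most two, then $X$ is rational.
\end{corollary}

\begin{proof}
The manifold $Y$ of Theorem~\ref{main}(2) is dominated by $X$, so it is rationally connected. As $\dim Y\le2$, it is rational.
\end{proof}

\begin{corollary}\label{fano}
Let $X$ be a projective manifold of dimension $n\ge2$ and Picard number one. If $X$ carries a non-zero holomorphic vector field with a zero, then $X$ is birational to $Y\times\P^2$ for a projective manifold $Y$. In particular, a Fano fourfold of Picard number one with infinite automorphism group is rational.
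\end{corollary}

\begin{proof}
Suppose first that the vector field vanishes along a divisor $D$. Then $D$ is ample and $H^0(X,TX\otimes\O(-D))\ne0$. By a theorem of J. Wahl \cite{Wa}, this implies $X\simeq\P^n$. Otherwise every source has dimension at most $n-2$, and Theorem~\ref{main}(2) applies.

The automorphism group of a Fano manifold is a linear algebraic group. If it is infinite, it contains an additive or a multiplicative one-parameter subgroup. This has a fixed point by Borel's theorem, so there is a non-zero vector field with a zero. Fano manifolds are rationally connected \cite{KMM}. Hence for $n=4$ the surface $Y$ is rational.
\end{proof}

The residue formula also identifies $Y$ for many singular sources.

\begin{corollary}\label{nonuniruled}
In the situation of Theorem~\ref{main}, suppose that $Z$ has an irreducible component $Z_1$ of dimension $d\ge1$ that is not uniruled. Then $X$ is birational to $Z_1\times\P^{n-d}$, and every other $d$-dimensional component of $Z$ is uniruled.
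\end{corollary}

\begin{proof}
We first show that $\{\tilde Z_1\}\ne\{Y\}$ for every projective manifold $Y$ of dimension $e<d$. Otherwise there would be a dominant rational map $Y\times\P^{n-e}\dashrightarrow Z_1$. As $Z_1$ is not uniruled, this map would be constant on $\{y\}\times\P^{n-e}$ for general $y$. Then $Y$ would dominate $Z_1$, which is impossible.

By Theorem~\ref{beta}(3), the coefficient of $\{\tilde Z_1\}$ in $\beta(Z)$ is therefore the number of $d$-dimensional components having this class. It is positive, and $\beta(Z)=\{X\}$ is a single basis element. So $\{\tilde Z_1\}=\{X\}$, and no other $d$-dimensional component has this class. The same argument applies to any $d$-dimensional component that is not uniruled, so there is only one.
\end{proof}

\section{Examples}

We first compute a residue at a singular source.

\begin{example}\label{bundle}
Let $Y$ be a projective manifold, $L$ a line bundle on $Y$, and $s$ a section of $L$ whose divisor $D$ is smooth, possibly empty. For $m\ge1$ let $X$ be the bundle of lines in $\O\oplus L\oplus\dots\oplus L^m$, so that $n=\dim Y+m$. The nilpotent endomorphism
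\[
(x_0,\dots,x_m)\longmapsto(0,sx_0,\dots,sx_{m-1})
\]
induces a vector field $v$ on $X$. It has one zero in each fiber over $Y\setminus D$, and it vanishes identically over $D$. Its zero set is thus
\[
Z=\Sigma\cup X_D,
\]
where $\Sigma\simeq Y$ is the section defined by $L^m$, and $X_D$ is the $\P^m$-bundle over $D$. The set $Z$ is connected, and it is a source since the linear part is nilpotent. As $\Sigma\cap X_D\simeq D$, additivity gives
\[
\beta_n(Z)=\{\Sigma\}+\{X_D\}-\{\Sigma\cap X_D\}=\{Y\}+\{D\}-\{D\}=\{Y\}.
\]
This equals $\{X\}$, in agreement with Theorem~\ref{main}. If $m\ge2$ and $D\ne\emptyset$, the components of $Z$ of largest dimension are those of $X_D$, and their contribution cancels completely. So the variety $Y$ in Theorem~\ref{main}(2) cannot in general be taken to be a component of largest dimension.
\end{example}

The remaining examples show that the statements cannot be improved in the obvious ways.

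\begin{example}
Take $L=\O$ and $s=1$ in Example~\ref{bundle}. Then $X=Y\times\P^m$ and $Z\simeq Y$. If $Y$ has positive dimension and is not uniruled, the first paragraph of the proof of Corollary~\ref{nonuniruled} shows that $X$ is not birational to a product with $\P^{m+1}$. So the exponent $n-d$ in Theorem~\ref{main} is optimal.

Now let $Y$ be the threefold of Artin and Mumford \cite{AM}, which is unirational but not stably rational. Then $X$ is rationally connected and not rational. So the bound two in Corollary~\ref{rc} is optimal.
\end{example}

\begin{example}
Let $C$ be a curve of positive genus. Consider the vector field $w\,\partial/\partial w$ on $C\times\P^1$, and blow up a point of $C\times\{0\}$. Let $z$ be a coordinate on $C$ centered at this point. In the chart $z=uw$, the lifted vector field is
\[
w\frac{\partial}{\partial w}-u\frac{\partial}{\partial u}.
\]
It has an isolated zero with eigenvalues $\pm1$, and the surface is not rational. So the half-plane condition cannot be dropped from Theorem~\ref{main} or from Corollary~\ref{onezero}.
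\end{example}

\begin{example}
Let $G$ be a finite group of order $n$, permuting the factors of $(\P^1)^n$ through its regular representation. Simultaneous translation in all the factors descends to an action of the additive group on $X=(\P^1)^n/G$, with exactly one fixed point. The normal projective variety $X$ has only quotient singularities and is birational to $\C^n/G$. D. Saltman \cite{Sa} found groups $G$ for which $\C^n/G$ is not rational. So smoothness is needed in Theorem~\ref{unipotent}. Theorem~\ref{vanishing} still shows that $\beta(X)$ is the class of $\P^n$, but for a singular variety $\beta(X)$ need not be the birational class of $X$.
\end{example}

\end{document}
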